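\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Conv}{\mathcal{C}}
\newcommand{\Lip}{\mathcal{L}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bPhi}{\overline{\Phi}}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
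\title{Gradient Bounds for Anisotropic Diffusion Equations\\ by Projection onto Convex Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study bounded weak solutions of
\[
\dot u-\dv a(t,\nabla u)=-\dv F,
\]
where $a$ is measurable in time, monotone in the gradient, and grows like the derivative of an anisotropic Young function $\Phi$. The growth rates of $\Phi$ in different directions may be any numbers in $(1,\infty)$. Gradient estimates are known when these rates are close to each other, and for some stationary equations with a coordinatewise structure. We remove both restrictions. For every $q>1$ we show that $\Phi^*(F)\in L^q_\loc$ implies $\Phi(\nabla u)\in L^q_\loc$. Under a weak form of strict monotonicity, and for $F$ H\"older continuous in space, we show that $\nabla u$ is locally bounded. The proof tests the equation with $u-Pu$, where $P$ is the orthogonal projection onto a convex set built from Lipschitz functions, as in the invariance criterion of \cite{ADO14}. Applications concern orthotropic diffusion with arbitrary exponents, fully anisotropic variational integrals, and the $p$-Laplacian of a norm without curvature assumptions.
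\end{abstract}

\section{Introduction}\label{sec:intro}

In this article we prove interior gradient estimates for the scalar equation
\begin{equation}\label{eq:main}
\dot u-\dv a(t,\nabla u)=-\dv F\qquad\text{in }J\times\Omega
\end{equation}
when the diffusion has unrelated growth rates in different directions. Here $J$ is an open interval and $\Omega\subset\R^d$ is open. Growth is measured by a convex, even function $\Phi:\R^d\to[0,\infty)$ which is positive away from the origin and satisfies
\begin{equation}\label{eq:Phi}
s^{p_-}\Phi(\xi)\le\Phi(s\xi)\le s^{p_+}\Phi(\xi)\qquad(s\ge1,\ \xi\in\R^d)
\end{equation}
for some $1<p_-\le p_+<\infty$. Its convex conjugate is denoted by $\Phi^*$. The field $a:J\times\R^d\to\R^d$ is measurable in $t$ and continuous in $\xi$, and
\begin{align}
&D(t,\xi,\eta):=(a(t,\xi)-a(t,\eta))\cdot(\xi-\eta)\ge0,\label{eq:mon}\\
&a(t,\xi)\cdot\xi\ge\alpha\Phi(\xi)-\mu,\label{eq:coer}\\
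&\Phi^*(a(t,\xi))\le\beta\Phi(\xi)+\mu\label{eq:growth}
\end{align}
for all $t,\xi,\eta$, with constants $\alpha,\beta>0$ and $\mu\ge0$. The basic example is the \emph{orthotropic} equation
\begin{equation}\label{eq:ortho}
\dot u-\sum_{i=1}^d\partial_i\big(\abs{\partial_iu}^{p_i-2}\partial_iu\big)=-\dv F,
\end{equation}
with $\Phi(\xi)=\sum_i\abs{\xi_i}^{p_i}/p_i$.

For $\Phi(\xi)=\abs\xi^p$ and $p$-Laplace type ellipticity, the \emph{Calder\'on--Zygmund implication}
\begin{equation}\label{eq:CZ}
\Phi^*(F)\in L^q_\loc\quad\Longrightarrow\quad\Phi(\nabla u)\in L^q_\loc
\end{equation}
goes back to Iwaniec \cite{Iwa83} in the stationary case and to Acerbi and Mingione \cite{AM07} in the parabolic case; see also \cite{CP98} and the recent paper \cite{ABDM26}. The usual proof compares $u$ with solutions of the homogeneous equation and rests on a Lipschitz estimate for the latter.

For anisotropic $\Phi$ this Lipschitz estimate is itself the difficulty. Giaquinta \cite{Gia87} and Marcellini \cite{Mar91} found unbounded stationary solutions with $F=0$ when $p_+/p_-$ is large. The general theory accordingly assumes that the two exponents are close \cite{Mar89,Mar91,BDM13,BS24}. Starting with \cite{UU84}, one has asked whether such a gap condition is still needed for \emph{bounded} solutions. For general integrands, boundedness is known to relax it to conditions such as $p_+<p_-+1$ or $p_+<p_-+2$ \cite{Cho92,BF02,CKP11}. The results without a gap condition that we know of concern stationary equations with a coordinatewise structure. The closest ones are due to Bousquet and Brasco \cite{BB20} for all $p_i\ge2$, and to Bousquet, Brasco and Leone \cite{BBL24} for all $p_i\le2$; see also Lieberman \cite{Lie05}. To our knowledge the question has remained open for general $\Phi$ and for the evolution equation \eqref{eq:ortho} with arbitrary exponents. The same is true of \eqref{eq:CZ}.

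We show that no gap condition and no coordinatewise structure is needed. Theorem~\ref{thm:CZ} states that \eqref{eq:CZ} holds for every locally bounded solution and every $q>1$ under \eqref{eq:Phi}--\eqref{eq:growth} alone. In particular, $a$ need not be differentiable or strictly monotone. For stationary solutions, boundedness can be replaced by an integrability condition (Theorem~\ref{thm:stat}). Theorem~\ref{thm:Lip} states that $\nabla u$ is locally bounded if $F$ is H\"older continuous in $x$ and $D$ has a polynomial lower bound.

The method comes from the work of Arendt, Dier and Ouhabaz \cite{ADO14} on non-autonomous forms $\mathfrak a$, which extends Ouhabaz's criterion \cite{Ouh96}. To show that a solution stays in a closed convex set with projection $P$, they test the equation with $u-Pu$. The time derivative then yields the derivative of the squared distance to the set, and the diffusion is controlled by the sign of $\mathfrak a(t,Pu,u-Pu)$. We apply this to the set $\{v:\Phi(\nabla v)\le\lambda\}$, thickened near the boundary of a ball in order to localize. The solution does not stay in this set, but the same computation shows that it leaves it only slightly. Thus $P$ acts as a Lipschitz truncation. Unlike the classical truncation \cite{AF84}, it comes with a sign condition which holds for all monotone fields at once. No regularity theory for the homogeneous equation is used. That a variational problem can replace a Calder\'on--Zygmund decomposition is also the idea of Ouyang, Spector and Stockdale \cite{OSS26}, who use an obstacle problem for the Riesz transform.

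Section~\ref{sec:CZ} contains the projection argument and the proof of \eqref{eq:CZ}. The gradient bound is proved in Section~\ref{sec:Lip}, and examples are discussed in Section~\ref{sec:appl}. Some elementary tools are collected in the Appendix.

\section{Projections and higher integrability}\label{sec:CZ}

We assume \eqref{eq:Phi}--\eqref{eq:growth} and $\Phi^*(F)\in L^1_\loc(J\times\Omega)$. A constant is called \emph{structural} if it depends only on $p_-,p_+,\alpha,\beta$. We put $\bPhi(r):=\max_{\abs\xi\le r}\Phi(\xi)$. This function is continuous and strictly increasing, and $\bPhi(sr)\le s^{p_+}\bPhi(r)$ for $s\ge1$.

\begin{definition}
A function $u\in L^\infty_\loc(J\times\Omega)$ is a \emph{bounded weak solution} if its spatial gradient $\nabla u$ and $\Phi(\nabla u)$ are locally integrable and \eqref{eq:main} holds in the sense of distributions.
\end{definition}

For such a solution we write
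\[
G:=\Phi(\nabla u),\qquad X:=a(t,\nabla u)-F .
\]
Then $\dot u=\dv X$, and $\Phi^*(X)$ is locally integrable by Lemma~\ref{lem:young}. Fix $(t_0,x_0)$ and $R,T>0$. For $\frac12\le s\le1$ let
\[
B_s:=\{x:\abs{x-x_0}<sR\},\qquad I_s:=(t_0-sT,t_0),\qquad Q_s:=I_s\times B_s .
\]
We always suppose that $\overline{Q_1}\subset J\times\Omega$. The first main result is the following.

\begin{theorem}\label{thm:CZ}
Let $u$ be a bounded weak solution, let $\omega$ be its essential oscillation on $Q_1$, and let $1<q<\infty$. Then
\begin{equation}\label{eq:CZest}
\iint_{Q_{1/2}}\Phi(\nabla u)^q\le C\iint_{Q_1}\Big(\Phi^*(F)+\mu+\bPhi\Big(\frac\omega R\Big)+\frac{\omega^2}T\Big)^q,
\end{equation}
where $C$ depends only on $q,p_-,p_+,\alpha,\beta$.
\end{theorem}

The exponent on the left cannot be improved, since every time-independent $u$ solves the autonomous equation with $F=a(\nabla u)$.

The proof needs three lemmas. For $\lambda>0$ the set $K:=\{\Phi\le\lambda\}$ is a symmetric convex body, so that $\sigma(h):=\max_{\xi\in K}\xi\cdot h$ is a norm. If $B$ is a ball or $B=\R^d$, we denote by $\Lip_\lambda(B)$ the set of Lipschitz functions $v$ on $B$ with $\Phi(\nabla v)\le\lambda$ a.e. Equivalently,
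\begin{equation}\label{eq:sigma}
v(x)-v(y)\le\sigma(x-y)\qquad(x,y\in B).
\end{equation}
This set is stable under maxima, minima, change of sign and addition of constants. For a ball it is closed and convex in $L^2(B)$. The first lemma describes its normal vectors.

\begin{lemma}\label{lem:normal}
Let $B$ be a ball and $v\in\Lip_\lambda(B)$. Let $w\in W^{1,1}(B)\cap L^\infty(B)$ have compact support in $B$ and satisfy
\begin{equation}\label{eq:normal}
\int_Bw\,(\tilde v-v)\le0\qquad(\tilde v\in\Lip_\lambda(B)).
\end{equation}
Put $Z:=\{w\ne0\}$. Then the following hold.
\begin{enumerate}
\item[\rm a)] $\int_Bb(\nabla v)\cdot\nabla w\ge0$ for every continuous monotone map $b:\R^d\to\R^d$.
\item[\rm b)] $\Phi(\nabla v)=\lambda$ a.e.\ on $Z$.
\item[\rm c)] $\lambda\abs Z\le\int_Z\Phi(\nabla v+\nabla w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) The Yosida approximations $b_j$ of $b$ are monotone and Lipschitz, satisfy $\abs{b_j}\le\abs b$, and converge pointwise to $b$ \cite[Proposition 2.6]{Bre73}. Since $\nabla v$ is bounded and $\int\nabla w=0$, it suffices to treat the maps $b_j(\xi)-b_j(0)+\xi/j$. So we may assume that $b$ is Lipschitz and strongly monotone with $b(0)=0$.

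Extend $w$ by zero, and extend $v$ by $\inf_{y\in B}(v(y)+\sigma(x-y))$. Truncating this extension between $\pm(c-\sigma(x))^+$ with $c$ large, we may assume that $v\in\Lip_\lambda(\R^d)$ has compact support. For $\eps>0$ there is a unique $v_\eps\in H^1(\R^d)$ such that
\begin{equation}\label{eq:res}
\int(v_\eps-v)\varphi+\eps\int b(\nabla v_\eps)\cdot\nabla\varphi=0\qquad(\varphi\in H^1(\R^d)),
\end{equation}
because the operator in question is Lipschitz and strongly monotone.

Let $h\ne0$. Subtract \eqref{eq:res} from its translate by $h$ and take $\varphi=(v_\eps(\cdot+h)-v_\eps-\sigma(h))^+$. The gradient term is non-negative, and \eqref{eq:sigma} gives $\int\varphi^2\le0$. Hence $v_\eps\in\Lip_\lambda(\R^d)$. In particular, $v_\eps$ and $b(\nabla v_\eps)$ are bounded, and \eqref{eq:res} extends to $\varphi=w$. By \eqref{eq:normal},
\begin{equation}\label{eq:signeps}
\int b(\nabla v_\eps)\cdot\nabla w=\frac1\eps\int w\,(v-v_\eps)\ge0 .
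\end{equation}
The choice $\varphi=v_\eps-v$ gives, for some $c>0$,
\[
\frac1\eps\norm{v_\eps-v}_2^2+c\norm{\nabla(v_\eps-v)}_2^2\le-\int b(\nabla v)\cdot\nabla(v_\eps-v).
\]
Thus $v_\eps\to v$ weakly in $H^1$ as $\eps\to0$. The right-hand side then tends to zero, so the convergence is strong. Along a subsequence $\nabla v_\eps\to\nabla v$ a.e.\ and boundedly, and a) follows from \eqref{eq:signeps}.

b) Let $y\in B$ be a Lebesgue point of $w$ with $w(y)>0$ at which $v$ is differentiable. Suppose that $\Phi(\nabla v(y))<\lambda$, and let
\[
g(x):=v(x)-v(y)+\sigma(x-y).
\]
By \eqref{eq:sigma}, $0\le g(x)\le C\abs{x-y}$, and $g$ is non-decreasing along each ray from $y$. As $-\nabla v(y)$ is an interior point of $K$, we also have $g(x)\ge c\abs{x-y}$ near $y$, with $c>0$. So for small $\eps$ the function $(\eps-g)^+$ vanishes outside the ball $B(y,\eps/c)$, and its integral is at least $c'\eps^{d+1}$. Therefore
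\[
\int w\,(\eps-g)^+\ge c'w(y)\,\eps^{d+1}-\eps\int_{B(y,\eps/c)}\abs{w-w(y)}>0
\]
for small $\eps$. But $v+(\eps-g)^+=\max\{v,\,v(y)+\eps-\sigma(\cdot-y)\}$ belongs to $\Lip_\lambda(B)$, which contradicts \eqref{eq:normal}. For points with $w(y)<0$, consider $(-v,-w)$.

c) The Moreau envelopes $\Phi_j$ of $\Phi$ are convex and $C^1$, and they increase to $\Phi$. Since $\nabla w=0$ a.e.\ outside $Z$, part a) with $b=\nabla\Phi_j$ yields
\[
\int_Z\Phi(\nabla v+\nabla w)\ge\int_Z\Phi_j(\nabla v)+\int_B\nabla\Phi_j(\nabla v)\cdot\nabla w\ge\int_Z\Phi_j(\nabla v).
\]
Now let $j\to\infty$ and use b).
\end{proof}

Part a) is the invariance criterion of \cite{Ouh96}, in the nonlinear form of \cite{Bar96}, for the set $\Lip_\lambda$. The invariance of gradient constraints under resolvents goes back to \cite{BS68}, and a related inequality in optimal transport is proved in \cite{DMSV16}. Part b) is familiar for Kantorovich potentials; see \cite{EG99}.

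Next we localize. Let $\frac12\le s<s'\le1$, $\delta:=s'-s$ and $m>0$. Define
\begin{align*}
\psi(x)&:=\min\Big\{2m,\ \frac{4m}{\delta R}\big(\abs{x-x_0}-sR\big)^+\Big\},\\
\Conv&:=\{v+z:\ v\in\Lip_\lambda(B_{s'}),\ \abs z\le\psi\text{ a.e.}\}.
\end{align*}
The set $\Conv$ is the sum of a closed convex set and a weakly compact convex set, so it is closed and convex in $L^2(B_{s'})$. Let $P$ be the orthogonal projection onto $\Conv$. It is characterized by $Pg\in\Conv$ and
\begin{equation}\label{eq:proj}
\int(g-Pg)(\tilde g-Pg)\le0\qquad(\tilde g\in\Conv).
\end{equation}

\begin{lemma}\label{lem:proj}
Let $g\in W^{1,1}(B_{s'})$ satisfy $\abs{g-v_0}\le m$ for some $v_0\in\Lip_\lambda(B_{s'})$, and let $w:=g-Pg$. Then there is $v\in\Lip_\lambda(B_{s'})$ such that $(v,w)$ satisfies the hypotheses of Lemma~\ref{lem:normal} and
\[
\abs w\le2m,\qquad w=g-v\ \text{ on }B_s,\qquad \nabla w=(\nabla g-\nabla v-\zeta)\one_{\{w\ne0\}},
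\]
where $\zeta:=\sign(w)\nabla\psi$. In particular, $\abs\zeta\le4m/(\delta R)$.
\end{lemma}

\begin{proof}
Write $Pg=v+z$. For given $v$ the best choice of $z$ is the truncation of $g-v$ between $\pm\psi$. Hence $v$ minimizes $\int((\abs{g-v}-\psi)^+)^2$ over $\Lip_\lambda(B_{s'})$, and for any minimizer $v$,
\[
w=(g-v-\psi)^+-(v-g-\psi)^+ .
\]
Truncating $v$ between $v_0-m$ and $v_0+m$ does not increase $\abs{g-v}$. So we may assume that $\abs{g-v}\le2m$. Then $\abs w\le2m-\psi$, which vanishes near $\partial B_{s'}$. The formulas for $w$ and $\nabla w$ follow, and \eqref{eq:normal} is \eqref{eq:proj} with $\tilde g=\tilde v+z$.
\end{proof}

The third lemma is a one-sided version of the identity in \cite[Lemma 2.3]{ADO14}. We prove it with backward differences, as in \cite{AL83}.

\begin{lemma}\label{lem:dist}
Let $u$ be a bounded weak solution and $w(t):=u(t)-Pu(t)$. Assume that for a.e.\ $t\in I_{s'}$ the function $w(t)$ lies in $W^{1,1}(B_{s'})$ and has compact support, and that $\Phi(\nabla w)\in L^1(Q_{s'})$. Then for a.e.\ $t_1<t_2$ in $I_{s'}$,
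\[
\tfrac12\norm{w(t_2)}_2^2+\int_{t_1}^{t_2}\!\!\int X\cdot\nabla w\le\tfrac12\norm{w(t_1)}_2^2 .
\]
\end{lemma}

\begin{proof}
For $t'<t$ outside a null set, the equation gives
\[
\int(u(t)-u(t'))\varphi=-\int_{t'}^t\!\int X\cdot\nabla\varphi\qquad(\varphi\in C_c^\infty(B_{s'})).
\]
By mollification and Lemma~\ref{lem:avg} we may take $\varphi=w(t)$. Put $X_h(t):=\frac1h\int_{t-h}^tX$. By \eqref{eq:proj} we have $\int(Pu(t)-Pu(t-h))\,w(t)\ge0$. Hence
\begin{align*}
\tfrac12\norm{w(t)}_2^2-\tfrac12\norm{w(t-h)}_2^2
&\le\int(w(t)-w(t-h))\,w(t)\\
&\le\int(u(t)-u(t-h))\,w(t)=-h\int X_h(t)\cdot\nabla w(t).
\end{align*}
Divide by $h$, integrate over $(t_1,t_2)$, and let $h\to0$ using Lemma~\ref{lem:avg}. This gives the claim at Lebesgue points of $\norm{w(\cdot)}_2^2$.
\end{proof}

We combine the three lemmas in the form in which they will be used.

\begin{proposition}\label{prop:basic}
Let $u$ be a bounded weak solution. Suppose that for a.e.\ $t\in I_{s'}$ there is $v_0\in\Lip_\lambda(B_{s'})$ with $\abs{u(t)-v_0}\le m$ on $B_{s'}$. Let $w(t):=u(t)-Pu(t)$ and $Z:=\{w\ne0\}\subset Q_{s'}$. Then $w(t)$ has compact support in $B_{s'}$ for a.e.\ $t$, and there are measurable fields $\eta,\zeta$ on $Z$ with the following properties.
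\begin{enumerate}
\item[\rm a)] $\abs w\le2m$, $\ \nabla w=(\nabla u-\eta-\zeta)\one_Z$, $\ \Phi(\eta)=\lambda$ and $\abs\zeta\le4m/(\delta R)$.
\item[\rm b)] $u(t)-w(t)\in\Lip_\lambda(B_s)$ for a.e.\ $t$. Hence $Q_s\cap\{G>\lambda\}\subset Z$ up to a null set.
\item[\rm c)] $\lambda\abs Z\le\iint_Z\Phi(\nabla u-\zeta)$.
\item[\rm d)] With $D=D(t,\nabla u,\eta)$,
\begin{multline*}
\esssup_{t\in I_s}\tfrac12\norm{w(t)}_2^2+\iint_{Z\cap Q_s}D
\le\frac{4m^2}{\delta T}\abs Z\\
+2\iint_Z\abs{(a(t,\nabla u)-a(t,\eta))\cdot\zeta}
+2\int_{I_{s'}}\Big\lvert\int F\cdot\nabla w\,\d x\Big\rvert\,\d t .
\end{multline*}
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:proj} to $u(t)$ and put $\eta:=\nabla v$ on $Z$. Since $P$ is continuous, $w$ is jointly measurable. So are $\nabla w$, $\zeta$ and $\eta=\nabla u-\nabla w-\zeta$. Assertions a), b) and c) follow from Lemmas~\ref{lem:normal} and~\ref{lem:proj}. By a), Lemma~\ref{lem:dist} applies.

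Let $Z_t$ be the section of $Z$ at time $t$. Lemma~\ref{lem:normal}\,a) with $b=a(t,\cdot)$ gives
\begin{align*}
\int X\cdot\nabla w&\ge\int_{Z_t}(a(t,\nabla u)-a(t,\eta)-F)\cdot\nabla w\\
&=\int_{Z_t}D-\int_{Z_t}(a(t,\nabla u)-a(t,\eta))\cdot\zeta-\int F\cdot\nabla w .
\end{align*}
Insert this in Lemma~\ref{lem:dist} with $t_2\in I_s$, and average over $t_1\in I_{s'}\setminus I_s$. Since $D\ge0$ and $\frac12\norm{w(t_1)}_2^2\le2m^2\abs{Z_{t_1}}$, each term on the left of d) is bounded by half of the right-hand side.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CZ}]
We may assume that $\omega>0$ and that the right-hand side of \eqref{eq:CZest} is finite. Denote by $H_0$ the bracket appearing there, and let $H:=\delta^{-p_+}H_0$. In this proof $C$ is structural, and $C_\eps$ depends in addition on $\eps\in(0,1)$.

For $\lambda>0$ we apply Proposition~\ref{prop:basic} with $m=\omega$ and a constant function $v_0$. Then $\Phi(\zeta)\le CH$ and $m^2/(\delta T)\le H$. By c) and Lemma~\ref{lem:young}\,a) there is a structural $C_1\ge1$ with
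\[
\lambda\abs Z\le C_1\iint_Z(G+H).
\]
Let $\theta:=1/(4C_1)$. For $0<\kappa\le\theta$ put
\[
S:=\iint_{Q_{s'}\cap\{G>\theta\lambda\}}G,\qquad S':=\iint_{Q_{s'}\cap\{H>\kappa\lambda\}}H .
\]
Then
\begin{equation}\label{eq:split}
\iint_ZG\le\theta\lambda\abs Z+S,\qquad\iint_ZH\le\kappa\lambda\abs Z+S',
\end{equation}
and therefore $\lambda\abs Z\le2C_1(S+S')$.

By Lemma~\ref{lem:young}\,b) and \eqref{eq:growth}, on $Z$ we have
\[
\abs{(a(t,\nabla u)-a(t,\eta))\cdot\zeta}+\abs{F\cdot\nabla w}\le C\eps(G+\lambda)+C_\eps H .
\]
By \eqref{eq:mon} and Lemma~\ref{lem:young}\,d), $D\ge\frac\alpha4G\one_{\{G>M\lambda\}}-C\mu$ on $Z$, with a structural $M\ge1$. So b) and d) of Proposition~\ref{prop:basic} give
\[
\iint_{Q_s\cap\{G>M\lambda\}}G\le\iint_Z\big(C\eps(G+\lambda)+C_\eps H\big).
\]
Choose $\kappa:=\min\{\theta,\eps/C_\eps\}$. By \eqref{eq:split} and the bound for $\lambda\abs Z$, we obtain with new constants
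\begin{equation}\label{eq:level}
\iint_{Q_s\cap\{G>M\lambda\}}G\le C\eps\,S+C_\eps S'\qquad(\lambda>0).
\end{equation}

From this level set inequality we conclude in the usual way, as in \cite{AM07}. For $k>0$ let $\Theta(s):=\iint_{Q_s}G\min\{G,k\}^{q-1}$, which is finite. Multiply \eqref{eq:level} by $(q-1)\lambda^{q-2}$ and integrate over $0<\lambda<k/M$. This yields
\[
M^{1-q}\Theta(s)\le C\eps\,\theta^{1-q}\Theta(s')+C_\eps\kappa^{1-q}\delta^{-p_+q}\iint_{Q_1}H_0^q .
\]
Fix $\eps$ so small that $C\eps(M/\theta)^{q-1}\le2^{-p_+q-1}$, and iterate along $s_j=1-2^{-j-1}$. Since $\Theta(s_j)\le\Theta(1)<\infty$, we find $\Theta(\frac12)\le C(q)\iint_{Q_1}H_0^q$. Letting $k\to\infty$ completes the proof.
\end{proof}

For stationary solutions the oscillation can be replaced by the function itself, so that unbounded solutions are covered as well.

\begin{theorem}\label{thm:stat}
Let $a$ and $F$ be independent of $t$. Let $u\in W^{1,1}_\loc(\Omega)$ with $\Phi(\nabla u)\in L^1_\loc(\Omega)$ satisfy $\dv a(\nabla u)=\dv F$. Then for $1<q<\infty$,
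\[
\int_{B_{1/2}}\Phi(\nabla u)^q\le C\int_{B_1}\Big(\Phi^*(F)+\mu+\bPhi\Big(\frac{\abs u}R\Big)\Big)^q,
\]
where $C$ depends only on $q,p_-,p_+,\alpha,\beta$.
\end{theorem}

\begin{proof}
Assume that the right-hand side is finite. Let
\[
H:=\Phi^*(F)+\mu+\bPhi\Big(\frac{4\abs u}{\delta R}\Big),\qquad\theta:=2^{-p_+-1},\qquad0<\kappa\le\theta,
\]
and define $S,S'$ as before, with $B_{s'}$ in place of $Q_{s'}$. It suffices to prove \eqref{eq:level} on balls, since the last step of the previous proof then applies. By Lemma~\ref{lem:avg}, every compactly supported $\varphi\in W^{1,1}$ with $\Phi(\nabla\varphi)\in L^1$ is an admissible test function.

Define $m$ by $\bPhi(4m/(\delta R))=\kappa\lambda$. Let $g$ be the truncation of $u$ between $\pm m$, and let $A:=B_{s'}\cap\{\abs u>m\}$. Since $H>\kappa\lambda$ on $A$,
\begin{equation}\label{eq:A}
\int_A(\lambda+H)\le\frac2\kappa S',\qquad\int_AG\le S+\frac1\kappa S'.
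\end{equation}
Test with $\chi(u-g)$, where $\chi\in C_c^\infty(B_{s'})$, $0\le\chi\le1$, $\chi=1$ on $B_s$ and $\abs{\nabla\chi}\le4/(\delta R)$. By \eqref{eq:coer}, \eqref{eq:growth} and Lemma~\ref{lem:young}\,b),
\begin{equation}\label{eq:onA}
\int_{A\cap B_s}G\le C\eps\int_AG+C_\eps\int_AH .
\end{equation}

Next apply Lemma~\ref{lem:proj} to $g$ with $v_0=0$, and let $Z=\{w\ne0\}$. Now $\Phi(\zeta)\le\kappa\lambda$. Lemma~\ref{lem:normal}\,c) gives $\lambda\abs Z\le2^{p_+-1}\int_Z(G+\kappa\lambda)$, whence $\lambda\abs Z\le2^{p_+}S$. Testing with $w$ and using Lemma~\ref{lem:normal}\,a), we get
\[
\int_Z(a(\nabla u)-a(\nabla v)-F)\cdot(\nabla g-\nabla v-\zeta)\le0 .
\]
On $Z\setminus A$ we have $\nabla g=\nabla u$. As before, the integrand there is at least
\[
\tfrac\alpha4G\one_{\{G>M\lambda\}}-C\eps(G+\lambda)-C_\eps(H+\kappa\lambda).
\]
On $Z\cap A$ we have $\nabla g=0$, and the integrand is at least $-C\eps G-C_\eps(\lambda+H)$. These constants do not depend on $\kappa$, so we may choose $\kappa:=\min\{\theta,\eps/C_\eps\}$. Finally, $(B_s\cap\{G>M\lambda\})\setminus A\subset Z$ up to a null set. Together with \eqref{eq:split}, \eqref{eq:A} and \eqref{eq:onA}, this proves \eqref{eq:level}.
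\end{proof}

\section{Continuity and boundedness of the gradient}\label{sec:Lip}

We first record that Theorem~\ref{thm:CZ} gives continuity of $u$ with no further assumption on $a$.

\begin{proposition}\label{prop:holder}
Let $u$ be a bounded weak solution and let $F$ be locally bounded. Then $\nabla u\in L^q_\loc$ for all $q<\infty$. Moreover, $u$ is locally H\"older continuous with every exponent less than $1$ for the distance $\abs{x-y}+\abs{t-t'}^{1/2}$. The local norms are bounded in terms of the data and of local bounds for $u$ and $F$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:young}\,c), $\abs{\nabla u}+\abs X\le C(1+G+\abs F)$. Apply Theorem~\ref{thm:CZ} and Lemma~\ref{lem:camp}.
\end{proof}

To reach $q=\infty$ we need the field $a$ to distinguish nearby high level sets of $\Phi$. We assume that there are $c_0>0$ and $N,\lambda_*\ge1$ such that
\begin{equation}\label{eq:strict}
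D(t,\xi,\eta)\ge c_0\Big(\frac{\min\{1,\Phi(\xi)-\Phi(\eta)\}}{\Phi(\xi)}\Big)^N
\qquad\text{if }\Phi(\xi)\ge\Phi(\eta)\ge\lambda_* .
\end{equation}
The exponent $N$ is arbitrary, and nothing is required when $\xi$ and $\eta$ lie on the same level set. A sufficient condition is that, for some $c>0$ and $N_1\ge1$,
\begin{equation}\label{eq:strict2}
D(t,\xi,\eta)\ge c\Big(\frac{\min\{1,\abs{\xi-\eta}\}}{1+\abs\xi+\abs\eta}\Big)^{N_1}
\end{equation}
for all $\xi,\eta$ outside some ball. Indeed, if $\Phi(\xi)\ge\Phi(\eta)\ge1$, then Lemma~\ref{lem:young}\,c) gives $1+\abs\xi+\abs\eta\le C\Phi(\xi)$ and
\[
\min\{1,\Phi(\xi)-\Phi(\eta)\}\le C\Phi(\xi)\min\{1,\abs{\xi-\eta}\}.
\]
So \eqref{eq:strict} holds with $N=2N_1$.

\begin{theorem}\label{thm:Lip}
Assume \eqref{eq:Phi}--\eqref{eq:growth} and \eqref{eq:strict}. Let $F\in L^\infty_\loc(J;C^{\gamma}_\loc(\Omega))$ for some $0<\gamma\le1$. Then every bounded weak solution satisfies $\nabla u\in L^\infty_\loc(J\times\Omega)$. The local bounds depend on $u$ only through local bounds for $\abs u$.
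\end{theorem}

\begin{proof}
It suffices to bound $G$ on $Q_{1/2}$. We use an iteration of De Giorgi type. Its point is that once $u$ is uniformly close to $\Lip_\lambda$, the thickening $\psi$ can be taken small.

Let $\Lambda\ge\lambda_*$ be a large number, and let $\ell:=(N+4)/\gamma$ and $\nu:=4d+4$. For $k\ge0$ put
\begin{gather*}
s_k:=\tfrac12+2^{-k-1},\qquad\lambda_k:=\Lambda+1-2^{-k},\qquad\rho_k:=2^{k+2}\Lambda,\\
m_k:=\rho_k^{-\ell},\qquad Y_k:=\iint_{Q_{s_k}}(G-\lambda_k)^+ .
\end{gather*}
In this proof $C$ and $c$ are independent of $k$ and $\Lambda$. We show that for large $\Lambda$ the following two statements hold for all $k$:
\begin{enumerate}
\item[(i)] $Y_k\le m_k^\nu$;
\item[(ii)] for a.e.\ $t\in I_{s_k}$ there is $v_0\in\Lip_{\lambda_k}(B_{s_k})$ with $\abs{u(t)-v_0}\le m_k$ on $B_{s_k}$.
\end{enumerate}
Since $m_k\to0$, (i) then gives $G\le\Lambda+1$ a.e.\ on $Q_{1/2}$.

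\emph{The case $k=0$.} Proposition~\ref{prop:holder} with $q=\ell\nu+2$ gives
\[
Y_0\le\Lambda^{1-q}\iint_{Q_1}G^q\le C\Lambda^{-1}m_0^\nu .
\]
By \eqref{eq:Phi}, $\Lip_\Lambda(B_1)$ contains all functions with Lipschitz constant $L:=c\Lambda^{1/p_+}$. Choose $\kappa<1$ with $\kappa/(1-\kappa)=p_+(\ell+1)$, and let $v_0(x):=\inf_{y\in B_1}(u(t,y)+L\abs{x-y})$. As $u(t)$ is $\kappa$-H\"older continuous uniformly in $t$,
\[
0\le u(t)-v_0\le\sup_{r>0}(Cr^\kappa-Lr)\le CL^{-\kappa/(1-\kappa)}\le C\Lambda^{-1}m_0 .
\]
So (i) and (ii) hold for $k=0$ if $\Lambda$ is large.

\emph{The induction step.} Assume (i) and (ii) for $k$, and write $m=m_k$ and $\rho=\rho_k$. Apply Proposition~\ref{prop:basic} with
\[
s'=s_k,\qquad s=s_{k+1},\qquad\delta=2^{-k-2},\qquad\lambda=\lambda_k+\delta .
\]
Note that $\lambda_{k+1}=\lambda+\delta$, $\rho=\Lambda/\delta$ and $m\le\rho^{-3}$. For large $\Lambda$ we have $\abs\zeta\le Cm/\delta\le1$. By Proposition~\ref{prop:basic}\,c) and Lemma~\ref{lem:young}\,c),
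\[
\lambda\abs Z\le\iint_ZG+\frac{Cm}\delta\iint_Z(1+G).
\]
Since $\iint_ZG\le\lambda_k\abs Z+Y_k$, this gives
\[
\delta\abs Z\le Y_k+\frac{Cm}\delta\big(\Lambda\abs Z+Y_k\big).
\]
Here $m\Lambda/\delta\le\rho^{-2}\le\delta/\rho$. Hence, for large $\Lambda$,
\begin{equation}\label{eq:Zsmall}
\abs Z\le\frac4\delta Y_k,\qquad\iint_Z(1+G)\le C\rho\,Y_k .
\end{equation}

We now estimate the right-hand side of Proposition~\ref{prop:basic}\,d). On $Z$ we have
\[
\abs{a(t,\nabla u)}+\abs{a(t,\eta)}+\abs{\nabla w}\le C\Lambda(1+G).
\]
By \eqref{eq:Zsmall}, the first two terms are therefore at most $C\rho^2mY_k$. For the third term, extend $F(t)$ from $B_1$ to a $\gamma$-H\"older function on $\R^d$, and let $F_m$ be its mollification at scale $m$. Then $\abs{F-F_m}\le Cm^\gamma$ and $\abs{\dv F_m}\le Cm^{\gamma-1}$. Since $\abs w\le2m$,
\[
\Big\lvert\int F\cdot\nabla w\Big\rvert\le\int\abs{F-F_m}\abs{\nabla w}+\int\abs{\dv F_m}\abs w\le Cm^\gamma\Lambda\int_{Z_t}(1+G).
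\]
Altogether, and because $m^\gamma=\rho^{-N-4}$,
\begin{equation}\label{eq:gain}
\esssup_{t\in I_s}\norm{w(t)}_2^2+\iint_{Z\cap Q_s}D\le C\rho^2m^\gamma Y_k=C\rho^{-N-2}Y_k .
\end{equation}

Consider a point of $Q_s$ at which $G>\lambda_{k+1}$. Up to a null set it lies in $Z$, and $\Phi(\eta)=\lambda$ there. If $G\le M\lambda$, then \eqref{eq:strict} gives $D\ge c\rho^{-N}\ge c\rho^{-N-1}G$. If $G>M\lambda$, then Lemma~\ref{lem:young}\,d) gives $D\ge\alpha G/8$ for large $\Lambda$. So \eqref{eq:gain} implies
\[
Y_{k+1}\le C\rho^{-1}Y_k\le2^{-\ell\nu}m^\nu=m_{k+1}^\nu
\]
for large $\Lambda$. This is (i) for $k+1$.

By Proposition~\ref{prop:basic}\,b), $u(t)-w(t)\in\Lip_{\lambda_{k+1}}(B_s)$. It remains to bound $h:=\norm{w(t)}_{L^\infty(B_s)}$, which is at most $2m\le1$. By Proposition~\ref{prop:holder}, $w(t)$ is $\frac12$-H\"older continuous on $B_s$ with constant $C\Lambda$. Hence $\abs{w(t)}\ge h/2$ on a subset of $B_s$ of measure at least $c(h/\Lambda)^{2d}$. With \eqref{eq:gain} and (i) we obtain, for a.e.\ $t\in I_s$,
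\[
h^{2d+2}\le C\Lambda^{2d}\norm{w(t)}_2^2\le C\Lambda^{2d}m^{4d+4}.
\]
Thus $h\le C\Lambda m^2\le C\rho^{-2}m\le2^{-\ell}m=m_{k+1}$ for large $\Lambda$. This is (ii) for $k+1$. None of the lower bounds imposed on $\Lambda$ depends on $k$, so the proof is complete.
\end{proof}

\begin{remark}\label{rem:f}
Theorem~\ref{thm:Lip} covers the equation $\dot u-\dv a(t,\nabla u)=f$ with $f\in L^\infty_\loc(J;L^r_\loc(\Omega))$ and $r>d$. Indeed, locally $f(t)=-\dv F(t)$, where $F(t)$ is the gradient of a Newton potential and is H\"older continuous with exponent $1-d/r$ (take $r<\infty$). For the Poisson equation in dimension $d\ge2$, the conclusion already fails when $r=d$.
\end{remark}

\section{Applications}\label{sec:appl}

We treat three model cases. Each of them removes a different restriction from earlier results.

\medskip
{\it I) Orthotropic diffusion with arbitrary exponents.}
Let $p_1,\dots,p_d\in(1,\infty)$, and let $c_i:J\to\R$ be measurable and bounded between two positive constants. Consider
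\[
a_i(t,\xi)=c_i(t)\abs{\xi_i}^{p_i-2}\xi_i,\qquad\Phi(\xi)=\sum_{i=1}^d\frac{\abs{\xi_i}^{p_i}}{p_i}.
\]

\begin{proposition}\label{prop:ortho}
Let $u$ be a bounded weak solution of \eqref{eq:main} for this field.\\
1) If $q>1$ and $\abs{F_i}^{p_i'}\in L^q_\loc$ for all $i$, then $\abs{\partial_iu}^{p_i}\in L^q_\loc$ for all $i$.\\
2) If $F\in L^\infty_\loc(J;C^\gamma_\loc(\Omega))$ for some $\gamma>0$, then $\nabla u$ is locally bounded. The same holds for a right-hand side $f$ as in Remark~\ref{rem:f}.
\end{proposition}

\begin{proof}
We have $\Phi^*(\zeta)=\sum_i\abs{\zeta_i}^{p_i'}/p_i'$, and \eqref{eq:Phi}--\eqref{eq:growth} are immediate. The classical inequality
\begin{equation}\label{eq:pineq}
(\abs y^{p-2}y-\abs z^{p-2}z)\cdot(y-z)\ge c\,\abs{y-z}^2(\abs y+\abs z)^{p-2},
\end{equation}
applied to the largest component of $\xi-\eta$, gives \eqref{eq:strict2} with $N_1=\max\{2,p_1,\dots,p_d\}$. Now use Theorems~\ref{thm:CZ} and~\ref{thm:Lip}.
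\end{proof}

In the stationary case, 2) contains the Lipschitz regularity proved in \cite{BB20,BBL24}, and it allows exponents on both sides of $2$. For the evolution equation with equal exponents $p_i=p\ge2$ and $F=0$, the gradient bound is proved in \cite{BBLV23}. For unequal exponents, H\"older continuity of $u$ was obtained in \cite{CMV23} in the range $2<p_i<\bar p(1+1/d)$, where $\bar p$ is the harmonic mean.

\medskip
{\it II) Fully anisotropic variational integrals.}
Let $W\in C^1(\R^d)$ be convex, and suppose that
\begin{equation}\label{eq:W}
C^{-1}\Phi(\xi)-C\le W(\xi)\le C\Phi(\xi)+C
\end{equation}
for some $\Phi$ as in \eqref{eq:Phi}. By a local minimizer we mean a function $u\in W^{1,1}_\loc(\Omega)$ with $W(\nabla u)\in L^1_\loc$ which minimizes $\int W(\nabla u)$ under compactly supported perturbations.

\begin{proposition}\label{prop:var}
Let $u$ be a locally bounded local minimizer.\\
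1) We have $u\in W^{1,q}_\loc(\Omega)$ for every $q<\infty$.\\
2) If $W$ is $C^2$ outside a ball and $\nabla^2W(\xi)\ge c\abs\xi^{-N_2}I$ there, for some $c>0$ and $N_2\ge0$, then $u$ is locally Lipschitz continuous.\\
3) The function $u$ is also locally Lipschitz continuous if $W(\xi)=\sum_{j=1}^n\abs{A_j\xi}^{p_j}$, where $p_j>1$ and the $A_j$ are matrices with trivial common kernel.
\end{proposition}

\begin{proof}
Let $a=\nabla W$. Convexity gives \eqref{eq:mon} and $a(\xi)\cdot\xi\ge W(\xi)-W(0)$, hence \eqref{eq:coer}. Moreover, for some $C'\ge1$,
\[
a(\xi)\cdot\zeta\le W(\xi+\zeta)-W(\xi)\le C'(\Phi(\xi)+\Phi(\zeta)+1).
\]
Thus $\Phi^*(a(\xi)/C')\le\Phi(\xi)+1$, and \eqref{eq:growth} follows from \eqref{eq:dual}. So $u$ is a stationary weak solution with $F=0$, and 1) follows from Theorem~\ref{thm:CZ}.

In case 2), integrate $\nabla^2W$ over the part of the segment $[\xi,\eta]$ within distance $1$ of $\xi$. This gives \eqref{eq:strict2} with $N_1=\max\{2,N_2\}$. In case 3), $\abs{A_j(\xi-\eta)}\ge c\abs{\xi-\eta}$ for some $j$, and \eqref{eq:strict2} follows from \eqref{eq:pineq}. In both cases Theorem~\ref{thm:Lip} applies.
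\end{proof}

In contrast to \cite{Cho92,BF02,CKP11,BS24}, there is no relation between the lower and upper growth exponents, and no upper bound on $\nabla^2W$. In 3) there may be more terms than coordinates, so the integrand need not be orthotropic in any basis.

\medskip
{\it III) The $p$-Laplacian of a norm without curvature.}
Let $\norm\cdot$ be a norm on $\R^d$ which is $C^1$ away from the origin. Its unit sphere may have flat pieces and unbounded curvature. Let $1<p<\infty$, $\Phi(\xi)=\norm\xi^p/p$ and $a=\nabla\Phi$.

\begin{proposition}
Let $f\in L^r_\loc(\Omega)$ with $r>d$. Then every weak solution $u\in W^{1,p}_\loc(\Omega)$ of $-\dv a(\nabla u)=f$ is locally Lipschitz continuous.
\end{proposition}

\begin{proof}
The equation has standard $p$-growth, so $u$ is locally bounded by De Giorgi's theorem \cite[Chapter 7]{Giu03}. We have $a(\xi)\cdot\eta\le\norm\xi^{p-1}\norm\eta$, with equality for $\eta=\xi$. Hence, for $\norm\xi\ge\norm\eta>0$,
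\[
D(\xi,\eta)\ge(\norm\xi^{p-1}-\norm\eta^{p-1})(\norm\xi-\norm\eta)\ge c\,\frac{(\Phi(\xi)-\Phi(\eta))^2}{\Phi(\xi)} .
\]
So \eqref{eq:strict} holds with $N=2$. Apply Theorem~\ref{thm:Lip} and Remark~\ref{rem:f}.
\end{proof}

For the $\ell^p$-norm with $f=0$ and $p\ge2$, this is the Lipschitz theorem of \cite{BBLV18}; see also \cite{Dem16}. For uniformly convex integrands and $f=0$, see \cite{FF97}.

\begin{remark}
The examples of \cite{Gia87,Mar91} satisfy all our assumptions except boundedness of $u$, so this hypothesis cannot be dropped from Theorem~\ref{thm:Lip}. Measurable dependence of $a$ on $x$ cannot be allowed either, by Meyers' linear example \cite{Mey63}. Condition \eqref{eq:W} is not implied by a mere two-sided bound $\abs\xi^{p_-}\le W(\xi)\le1+\abs\xi^{p_+}$, and we make no claim for such integrands. We do not know whether Theorem~\ref{thm:Lip} remains true without \eqref{eq:strict}.
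\end{remark}

\section{Appendix: Anisotropic Young functions}

We collect the standard facts used above. Write $p_-'=p_-/(p_--1)$. Replacing $\xi$ by $s^{1/(p_--1)}\xi$ in the supremum which defines $\Phi^*(s\zeta)$, and using \eqref{eq:Phi}, we obtain
\begin{equation}\label{eq:dual}
\Phi^*(s\zeta)\le s^{p_-'}\Phi^*(\zeta)\qquad(s\ge1).
\end{equation}

\begin{lemma}\label{lem:young}
Let $\xi,\eta,\zeta\in\R^d$ and $0<\eps\le1$.
\begin{enumerate}
\item[\rm a)] $\Phi(\xi+\eta)\le2^{p_+-1}(\Phi(\xi)+\Phi(\eta))$. The same holds for $\Phi^*$ with $p_-'$ in place of $p_+$.
\item[\rm b)] $\abs{\xi\cdot\zeta}\le\eps\Phi(\xi)+\eps^{-p_-'}\Phi^*(\zeta)$ and $\abs{\xi\cdot\zeta}\le\eps^{-p_+}\Phi(\xi)+\eps\Phi^*(\zeta)$.
\item[\rm c)] With $C$ depending on $\Phi$, we have $\abs\xi\le C(1+\Phi(\xi))$ and $\abs\zeta\le C(1+\Phi^*(\zeta))$. If $\abs\zeta\le1$, then $\Phi(\xi+\zeta)\le\Phi(\xi)+C\abs\zeta(1+\Phi(\xi))$.
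\item[\rm d)] There are structural constants $M\ge1$ and $C$ such that $D(t,\xi,\eta)\ge\frac\alpha4\Phi(\xi)-C\mu$ whenever $\Phi(\xi)>M\Phi(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part a) follows from convexity, \eqref{eq:Phi} and \eqref{eq:dual}. For b), apply Young's inequality to the pairs $(\eps\xi,\zeta/\eps)$ and $(\xi/\eps,\eps\zeta)$. The first two bounds in c) are Young's inequality with a unit vector. For the third, convexity gives
\[
\Phi(\xi+\zeta)-\Phi(\xi)\le\abs\zeta\,\Phi(\xi+\zeta/\abs\zeta),
\]
and we use a). For d), expand $D$ and use \eqref{eq:coer} and b):
\begin{multline*}
D(t,\xi,\eta)\ge\alpha\Phi(\xi)-2\mu-\eps\Phi^*(a(t,\xi))-\eps^{-p_+}\Phi(\eta)\\
-\eps\Phi(\xi)-\eps^{-p_-'}\Phi^*(a(t,\eta)).
\end{multline*}
If $\eps(\beta+1)\le\alpha/2$, then by \eqref{eq:growth} this is at least $\frac\alpha2\Phi(\xi)-C\Phi(\eta)-C\mu$.
\end{proof}

\begin{lemma}\label{lem:avg}
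Let $U,V$ be vector fields on a bounded cylinder or ball, extended by zero, such that $\Phi(U)$ and $\Phi^*(V)$ are integrable. Let the subscript $h$ denote either mollification in $x$ or averaging over $(t-h,t)$. Then $U_h\cdot V\to U\cdot V$ and $U\cdot V_h\to U\cdot V$ in $L^1$ as $h\to0$.
\end{lemma}

\begin{proof}
By the inequalities of Young and Jensen, $\abs{U_h\cdot V}\le(\Phi(U))_h+\Phi^*(V)$. The right-hand side converges in $L^1$, and $U_h\to U$ in measure. Vitali's theorem gives the first claim. The second is proved in the same way.
\end{proof}

\begin{lemma}\label{lem:camp}
Let $q>d+2$. Suppose that $\dot u=\dv X$, where $u$, $\nabla u$ and $X$ are in $L^q_\loc(J\times\Omega)$. Then $u$ is locally H\"older continuous with exponent $1-(d+2)/q$ for the parabolic distance. Its local seminorms are controlled by the local $L^q$-norms of $u$, $\nabla u$ and $X$.
\end{lemma}

\begin{proof}
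Let $Q=I\times B$ be a cylinder of radius $r$ and length $r^2$. Choose $0\le\chi\in C_c^\infty(B)$ with $\int\chi=1$ and $\abs{\nabla\chi}\le Cr^{-d-1}$. By the equation, the oscillation of $t\mapsto\int u(t)\chi$ on $I$ is at most $Cr^{-d-1}\iint_Q\abs X$. Together with Poincar\'e's inequality on time slices, this bounds the mean oscillation of $u$ on $Q$ by
\[
Cr^{-d-1}\iint_Q(\abs{\nabla u}+\abs X)\le Cr^{1-(d+2)/q}\big(\norm{\nabla u}_{L^q(Q)}+\norm X_{L^q(Q)}\big).
\]
By Campanato's criterion for the parabolic distance \cite{DaP65}, a bound $Cr^\kappa$ for the mean oscillation on all such cylinders, with $0<\kappa<1$, implies local $\kappa$-H\"older continuity.
\end{proof}

\end{document}
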